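\documentclass{amsart}
\usepackage[T1]{fontenc}
\usepackage{amsmath,amssymb,amsthm,fullpage}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{claim}[theorem]{Claim}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{observation}[theorem]{Observation}
\newtheorem{conjecture}[theorem]{Conjecture}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newcommand{\eps}{\varepsilon}

\title{Equitable Colorings in Graphs with Ore-Type Degree Conditions}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\begin{abstract}
A proper coloring is \emph{equitable} if its color classes differ in size by at most one. Kierstead and Kostochka [JCTB 2008] conjectured that for $k\ge3$, a graph in which $d(x)+d(y)\le 2k$ for every edge $xy$ has an equitable $k$-coloring unless it contains $K_{k+1}$ or $K_{a,2k-a}$ with $a$ odd. We prove this conjecture for all sufficiently large $k$, with no restriction on the number $n$ of vertices. For large $k$, it was previously known only when $k$ is linear in $n$. We also show that the bound $2k$ can be raised to $(2+\zeta)k$, for an absolute constant $\zeta>0$, if one excludes a family of complete multipartite graphs that interpolates between the two exceptions. This gives a sharp equitable version of a theorem of Reed. In the proof, a sparse set of color requests is used to control the clique-like parts of a graph.
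\end{abstract}
\maketitle

\section{Introduction}
An \emph{equitable $k$-coloring} of a graph $G$ is a partition of $V(G)$ into $k$ independent sets whose sizes differ by at most one. Such colorings model schedules in which conflicting jobs must be shared evenly, and by taking complements they correspond to clique factors. Hajnal and Szemer\'edi~\cite{HS} proved that an equitable $k$-coloring exists whenever $\Delta(G)<k$. Chen, Lih, and Wu~\cite{CLW} conjectured a Brooks-type extension: for $k\ge3$, the condition $\Delta(G)\le k$ suffices for every connected graph other than $K_{k+1}$ and, for odd $k$, $K_{k,k}$. See~\cite{KKX} for a survey.

A bound on the maximum degree can often be relaxed to a bound on the \emph{Ore-degree}
\[\theta(G)=\max\{d(x)+d(y):xy\in E(G)\}.\]
Kierstead and Kostochka~\cite{KK} showed that $\theta(G)<2k$ guarantees an equitable $k$-coloring, although this condition allows degrees close to $2k$. In the same paper, they proposed the following description of the next case.

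\begin{conjecture}[\cite{KK}]\label{conj}
Let $k\ge3$. If $\theta(G)\le2k$ and $G$ has no equitable $k$-coloring, then $G$ contains $K_{k+1}$ or $K_{a,2k-a}$ for some odd $a$.
\end{conjecture}

Conjecture~\ref{conj} strengthens the Chen--Lih--Wu conjecture. It is known for $k=3$~\cite{KK}, and graphs on $3k$ vertices were treated by Kierstead, Kostochka, Molla, and Yeager~\cite{KKMY}. The closest earlier result is due to Cheng, Li, Sun, and Wang~\cite{CLSW}. For every fixed $c>0$, they proved the conjecture for sufficiently large $n$-vertex graphs with $k\ge cn$, that is, when the color classes have bounded size.

\subsection{Our Results}
We prove Conjecture~\ref{conj} for all large $k$ and color classes of any size. Our theorem continues to hold well beyond $\theta(G)=2k$, where the two exceptions become the extreme members of one family.

\begin{definition}
A \emph{$k$-obstruction} is a complete multipartite graph with $q\ge2$ parts, of odd sizes $a_1,\dots,a_q$, such that $\sum_i\lceil a_i/2\rceil=k+1$.
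\end{definition}

A $k$-obstruction has $2k+2-q\le2k$ vertices and cannot be covered by $k$ independent sets of size at most two. Hence it has no equitable $k$-coloring. The cases $q=2$ and $q=k+1$ give $K_{a,2k-a}$ and $K_{k+1}$.

\begin{theorem}\label{thm:main}
There exist $\zeta>0$ and $k_0$ such that the following holds for all $k\ge k_0$. If $\theta(G)\le(2+\zeta)k$ and no subgraph of $G$ is a $k$-obstruction, then $G$ has an equitable $k$-coloring.
\end{theorem}

\begin{corollary}\label{cor:ore}
Conjecture~\ref{conj} holds for all $k\ge k_0$, even with $2k$ replaced by $2k+1$ in the degree condition.
\end{corollary}

Reed~\cite{Reed} proved that $\chi\le\lceil(\Delta+\omega)/2\rceil$ when $\Delta$ is large and the clique number $\omega$ is close to $\Delta$. As $\theta\le2\Delta$, the next statement is an equitable, Ore-type version of his theorem.

\begin{corollary}\label{cor:reed}
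Let $k\ge k_0$, let $\theta(G)\le(2+\zeta)k$, and suppose that $\theta(G)/2+\omega(G)\le2k$. Then $G$ has an equitable $k$-coloring unless it contains $K_{a,2k-a}$ for some odd $a$.
\end{corollary}

The obstruction with one part of size three and $k-1$ parts of size one has $\theta=2k+2$ and $\omega=k$. Thus neither $2k+1$ in Corollary~\ref{cor:ore} nor the bound on $\theta/2+\omega$ in Corollary~\ref{cor:reed} can be increased.

Our treatment of near-cliques resembles the proof of the flexible Brooks theorem of Bradshaw, Masa\v{r}\'ik, and Stacho~\cite[Section~2]{BMS}, which concerns colorings with \emph{requests} in the sense of Dvo\v{r}\'ak, Norin, and Postle~\cite{DNP}. Their proof colors the requested vertices first and observes that only clique-like components can prevent an extension. It repairs these components by withdrawing requests, and it bounds the cost by counting the edges that leave them. We borrow the ideas of precoloring and withdrawal, although none of their theorems. We color the sparse part of $G$ first. When a color threatens to become unusable on a near-clique, we either withdraw vertices from that color or request the color at one vertex of the near-clique. An edge count shows that few requests are needed. As in~\cite{BMS,DNP}, distributions with uniform marginals are also an important tool.

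Section~\ref{s:blocks} sets up this reduction. The division into sparse and dense parts comes from Reed~\cite{Reed}, and joining the vertices that send many edges to a near-clique is a device of Molloy and Reed~\cite{MR}. Section~\ref{s:small} treats a sparse part with $O(k)$ vertices. It uses absorption~\cite{RRS}, links in the style of Lo and Markstr\"om~\cite{LM}, and a random greedy process guided by fractional solutions, in the spirit of~\cite{GKLO}. Section~\ref{s:large} treats a larger sparse part. It uses the R\"odl nibble and the random ordering proof of the Caro--Wei bound (see~\cite{AS}), followed by shifts of vertices between classes as in~\cite{HS,KK}.

\subsection{Preliminaries}
Graphs are finite and simple. We use the inequalities of Azuma, McDiarmid, and Efron--Stein in their standard forms~\cite{BLM}. We also use the Chernoff bound, including the following form: a sum of independent $[0,d]$-valued variables with mean $\mu$ is at least $a>\mu$ with probability at most $(e\mu/a)^{a/d}$.

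\begin{theorem}[Haxell~\cite{Hax}]\label{thm:hax}
Let $d\ge1$. Suppose that the vertices of a graph are partitioned into parts of size at least $2d$, and that each vertex has at most $d$ neighbors outside its part. Then some independent set meets every part.
\end{theorem}

\begin{theorem}[Local lemma]\label{thm:lll}
Consider a finite family of bad events.
\begin{enumerate}
\item[(a)] \textup{(\cite[Theorem~2.1]{HSS})} Suppose that the events are determined by independent variables, and that each has probability at most $p$ and shares variables with at most $d$ bad events, itself included. If $4pd\le1$, then with positive probability no bad event occurs. Conditioning on this multiplies the probability of an event that shares variables with at most $d'$ bad events by at most $(1-2p)^{-d'}$.
\item[(b)] \textup{(\cite{ES,LS})} Suppose that each event prescribes some values of independent, uniformly random bijections. If, for every bad event, its probability and those of the bad events inconsistent with it sum to at most $1/4$, then with positive probability no bad event occurs.
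\end{enumerate}
\end{theorem}

The next lemma explains where the obstructions come from.

\begin{lemma}\label{lem:tutte}
Let $j\ge1$. A graph with at most $2j$ vertices and no equitable $j$-coloring contains a $j$-obstruction. Moreover, a $j$-obstruction with $q$ parts has Ore-degree at least
\begin{equation}\label{eq:ore}
2j+\frac{2(q-2)(j+1-q)}{q}.
\end{equation}
\end{lemma}
\begin{proof}
Let the graph have $n$ vertices. Then $n>j$, and the complement has no matching of size $n-j$. By the Tutte--Berge formula, deleting some set $X$ from the complement leaves $q\ge|X|+2j+2-n\ge2$ odd components. Merge all even components into one of the odd ones. We obtain a complete multipartite subgraph with odd part sizes $a_i$ and $\sum(a_i+1)=n-|X|+q\ge2j+2$. To reach equality, repeatedly delete two vertices from a part of size at least three, or one vertex if all parts are singletons.

A $j$-obstruction has $M=2j+2-q$ vertices. An edge between its two smallest parts has degree sum at least $2M(1-1/q)$, which equals~\eqref{eq:ore}.
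\end{proof}

\begin{proof}[Proof of Corollaries~\ref{cor:ore} and~\ref{cor:reed}]
We may assume that $\zeta<1/15$ and that $k_0$ is large. If $G$ has no equitable $k$-coloring, then Theorem~\ref{thm:main} gives a $k$-obstruction in $G$, say with $q$ parts. For $j=k$, the expression~\eqref{eq:ore} is concave in $q$ and exceeds $2k+1$ at $q=3$ and $q=k$. This proves Corollary~\ref{cor:ore}.

For Corollary~\ref{cor:reed}, suppose that $q\ge3$. Then~\eqref{eq:ore} gives $q\ge0.9k$. At most $k+1-q$ parts are not singletons, so there are two singleton parts. Hence $\theta(G)/2\ge2k+1-q\ge2k+1-\omega(G)$, a contradiction.
\end{proof}

For the rest of the paper, suppose that Theorem~\ref{thm:main} is false. Then there is a sequence of counterexamples $(G,k)$ with $k\to\infty$ and
\[\Theta:=\max\{\theta(G),2k\}=(2+o(1))k.\]
Asymptotic notation refers to this sequence, and we pass to subsequences freely. We fix a sufficiently small absolute constant $\eps>0$ and put $\lambda=\eps^{1/3}$. Except in Section~\ref{s:small}, the constants in $O(\cdot)$ are absolute, while those in $O_\eps(\cdot)$ may depend on $\eps$.

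\section{Dense Blocks and Requests}\label{s:blocks}
For $\eta>0$, call a nonempty vertex set \emph{$\eta$-dense} if it has at most $k$ vertices and induces minimum degree at least $(1-\eta)k$. Let $X_1,\dots,X_m$ be a maximal family of disjoint $\eps$-dense sets in $G$. Every vertex with a neighbor in $X_i$ has degree at most $(1+2\eps)k$. In particular, a vertex of $X_i$ has at most $3\eps k$ neighbors outside $X_i$.

Form $K_i$ by adding to $X_i$ every vertex with at least $0.9k$ neighbors in $X_i$. At most $4\eps k$ vertices are added, each with at most $0.11k$ neighbors outside $X_i$, and the sets $K_i$ are disjoint. We modify $G$ in three steps.
\begin{enumerate}
\item If $|K_i|=k+j$ with $j>0$, then by Lemma~\ref{lem:tutte}, $K_i$ contains $j$ disjoint nonadjacent pairs. Identify each pair to a single vertex, called a \emph{double} of $K_i$.
\item For every $i$, the unidentified vertices of $K_i$ form the \emph{block} $B_i$, and $C_i=B_i\cap X_i$ is its \emph{core}. Delete the edges between $B_i$ and the doubles of $K_i$. Make $B_i$ a clique, and make the doubles of $K_i$ a clique.
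\item Let $d_i(u)$ be the number of neighbors of $u$ in $C_i$ if $u\notin B_i$, and let $d_i(u)=0$ otherwise. Call $u$ \emph{$i$-heavy} if $d_i(u)\ge\lambda k$. For every $i$, make the $i$-heavy vertices a clique.
\end{enumerate}
Call the resulting graph $H$, and write $b(u)=\sum_i d_i(u)$. We have
\begin{equation}\label{eq:basic}
|C_i|\ge(1-9\eps)k,\qquad d_i(u)\le0.9k,\qquad b(u)\le1.1k,\qquad \sum_u d_i(u)\le3\eps k^2.
\end{equation}
A core vertex is never heavy, so it still has at most $3\eps k$ neighbors outside its block. There are at most $3\lambda^2k$ vertices that are $i$-heavy, so step~(3) adds at most $3\lambda b(u)$ edges at $u$.

The \emph{sparse part} $S$ consists of the vertices of $H$ in no block, including the doubles. Let $\Gamma=H[S]$ and $s=|S|/k$. From now on, $d(u)$ and $N(u)$ refer to $\Gamma$. For $u\in S$, put
\[D(u)=d(u)+\tfrac23b(u).\]
We call $u$ \emph{high} if $D(u)>\Theta/2$, and \emph{low} otherwise.

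\begin{lemma}\label{lem:gamma}
The following statements hold.
\begin{enumerate}
\item[(a)] We have $D(u)\le\Theta$ for every $u\in S$, and $D(u)+D(v)\le\Theta$ for every $uv\in E(\Gamma)$. In particular, the high vertices are independent.
\item[(b)] The graph $\Gamma$ contains no $\eps$-dense set and no $K_{a,2k-a}$ with $a$ odd.
\item[(c)] Every high vertex $u$ has $b(u)\le8\eps k$. At least $0.4|S|$ vertices are low.
\end{enumerate}
\end{lemma}
\begin{proof}
If $u\in S$ is not a double, then $d(u)\le d_G(u)-(1-3\lambda)b(u)$, so
\begin{equation}\label{eq:D}
D(u)\le d_G(u)-b(u)/4.
\end{equation}
If also $b(u)>0$, then $d_G(u)\le(1+2\eps)k$. A double has $D(u)\le0.22k+4\eps k\le k/4$. Hence every double and every heavy vertex of $S$ has $D(u)<(1-\eps)k$. A $G$-neighbor of a vertex of $K_i$ has degree at most $1.11k$ in $G$. It follows that $D(u)+D(v)<2k$ for every edge of $\Gamma$ that was added or is incident with a double. For all other edges,~\eqref{eq:D} applies. This proves~(a).

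An $\eps$-dense set of $\Gamma$ contains no double and no heavy vertex, so it could be added to the family $X_1,\dots,X_m$. Every edge of a $K_{a,2k-a}$ in $\Gamma$ has degree sum at least $2k$, so this subgraph lies in $G$. This proves~(b).

The first part of~(c) follows from~\eqref{eq:D}. A high vertex therefore has at least $0.9k$ neighbors in $\Gamma$, all of them low, while a low vertex has at most $1.1k$ neighbors. Counting edges gives the second part.
\end{proof}

\begin{observation}\label{ob:sparse}
Fix $\eta>0$, and suppose that $\Gamma$ has no $\eta$-dense set. If $A\subseteq S$ and $|A|\ge(1-\eta/2)k$, then more than $\eta k/5$ vertices of $A$ have more than $\eta k/5$ non-neighbors in $A$.
\end{observation}
Indeed, otherwise we could take $\lceil(1-\eta/2)k\rceil$ vertices of $A$ and delete those with many non-neighbors to obtain an $\eta$-dense set.

We now introduce requests. Choose a set $R$ of core vertices such that
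\begin{equation}\label{eq:R}
\bigl||R\cap Y|-|Y|/2\bigr|\le k^{2/3}
\end{equation}
whenever $Y$ is a core, the set of neighbors counted by some $d_i(u)$, or the set of neighbors counted by some $b(u)$. These sets have size $O(k)$, and each vertex lies in $O(k)$ of them. Hence a random subset works with positive probability, by the Chernoff bound and Theorem~\ref{thm:lll}(a).

We will build $k$ \emph{classes}, which are independent sets of $H$. A vertex of $R$ that has been put into a class is a \emph{request}. The \emph{load} of a class $I$ on $B_i$ is $\sum_{u\in I}d_i(u)$. Its \emph{light load} is the same sum without the $i$-heavy vertices, of which $I$ contains at most one. A class is \emph{safe} if its light load is less than $k/50$ on every block that it misses.

\begin{lemma}\label{lem:request}
Let $I$ be a class with light load at most $k/30$ on every block that it misses. Let $W$ contain at most $k/200$ vertices of each core. Then $I$ can be extended to a safe class by adding vertices of $R\setminus W$ one at a time, each in a missed block on which the light load is currently at least $k/50$. The same holds with load in place of light load, both in this rule and in the definition of safety.
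\end{lemma}
\begin{proof}
Let $I$ miss $B_i$. By~\eqref{eq:basic} and~\eqref{eq:R}, the number of vertices of $(R\cap C_i)\setminus W$ with no neighbor in $I$ is at least
\[\tfrac12\bigl((1-9\eps)k-0.9k\bigr)-2k^{2/3}-\frac k{30}-\frac k{200}\ge\frac k{100}.\]
Theorem~\ref{thm:hax} selects one such vertex in every missed block so that the selected vertices are independent. While some missed block has (light) load at least $k/50$, add its selected vertex to $I$.
\end{proof}

Deleting vertices of $S$ from a safe class keeps it safe. After adding one or two vertices to a safe class, we \emph{restore safety} by Lemma~\ref{lem:request}, with $W$ containing all earlier requests. Requests stay in their classes until the end of the proof of Proposition~\ref{prop:finish}. The following count ensures that $W$ is always small enough.

\begin{observation}\label{ob:count}
Suppose that, apart from $o(k)$ exceptional classes, each vertex belongs to at most two classes during a construction. Then each core contains at most $400\eps k$ requests at all times.
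\end{observation}
Indeed, the requests in $C_i$ lie in different classes. Each request in a non-exceptional class accounts for at least $k/50$ of the quantity $2\sum_u d_i(u)\le6\eps k^2$.

\begin{proposition}\label{prop:finish}
Suppose that there are disjoint safe classes $I_1,\dots,I_k\subseteq S\cup R$ that induce an equitable $k$-coloring of $\Gamma$, with at most $400\eps k$ requests in each core. Then $G$ has an equitable $k$-coloring.
\end{proposition}
\begin{proof}
Number the colors so that $|I_c\cap S|$ is nonincreasing. We give each block a \emph{palette} of $|B_i|$ colors. If $|K_i|>k$, the palette omits the colors of the doubles of $K_i$. Each other block, in turn, omits the next $k-|K_i|$ colors of the cyclic sequence $1,\dots,k,1,\dots$. Let $o_c$ be the number of omissions of $c$ of this second kind.

Suppose that the coloring of $S$ extends to a proper coloring of $H$ in which each block uses its palette. This yields a proper coloring of $G$ in which $c$ appears $|I_c\cap S|+m-o_c$ times. Both $|I_c\cap S|$ and $o_c$ are nonincreasing in $c$ and vary by at most one, so this coloring is equitable.

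To find the extension, first color the non-core vertices of the blocks one at a time from their palettes, restoring safety after each. Such a vertex has at most $0.12k$ neighbors outside its block and $O(\eps k)$ colored neighbors inside, and its palette omits at most $4\eps k$ colors. Hence a color is always available. Next, apply the last sentence of Lemma~\ref{lem:request} to each class. By the count in Observation~\ref{ob:count}, these two steps add only $O(\eps k)$ requests to each core. Finally, withdraw every request whose color is not in the palette of its block.

Now each block has at least $0.9k$ uncolored vertices, all in its core, and equally many unused colors in its palette. For each unused color, fewer than $k/50$ vertices of the core have a neighbor of that color. Independently for each block, assign the unused colors by a uniformly random bijection. A bad event either gives a vertex $x$ a color $c$ that is already on a neighbor of $x$, or gives a color $c$ to two adjacent vertices in different blocks. These have probability at most $(0.9k)^{-1}$ and $(0.9k)^{-2}$, respectively.

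The bad events that involve a given vertex have total probability $O(\eps)$. Those that use a given color in a given block have total probability at most $1/45+O(\eps)$. Inconsistent events must share a vertex or use the same color in the same block. Since $2/45+O(\eps)<1/4$, Theorem~\ref{thm:lll}(b) completes the coloring.
\end{proof}

We may assume that $s$ tends to a limit $\sigma\in[0,\infty]$. In each case we will construct the classes required by Proposition~\ref{prop:finish}, which contradicts the choice of $G$.

\section{Graphs with a Small Sparse Part}\label{s:small}
In this section $\sigma<\infty$, and implied constants may depend on $\eps$ and on our sequence of graphs. A class with at most three vertices is safe, so the next lemma settles the case $\sigma\le2$.

\begin{lemma}
If $\sigma\le2$, then $\Gamma$ has an equitable $k$-coloring.
\end{lemma}
\begin{proof}
By Lemma~\ref{lem:gamma}, $\theta(\Gamma)\le\Theta$ and $\omega(\Gamma)\le(1-\eps)k+1$. By~\eqref{eq:ore}, every $j$-obstruction in $\Gamma$ with $j=k-o(k)$ therefore has two parts. If $|S|\le2k$, we are done by Lemmas~\ref{lem:tutte} and~\ref{lem:gamma}(b).

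Suppose that $|S|=2k+p$ with $1\le p=o(k)$. Any $(2-o(1))k$ vertices contain an independent triple: either all are high, or we can take a low vertex and two nonadjacent non-neighbors of it. Remove $p$ disjoint independent triples. By Lemma~\ref{lem:tutte}, we are done unless the remaining $2(k-p)$ vertices split into sets $A,B$ of odd sizes $|A|\le|B|$ that are complete to each other. By the bound on $\theta(\Gamma)$, both sets induce maximum degree $o(k)$, and $A$ is independent if $|A|<k/2$.

Choose one of the removed triples, $T$. If $|A|=1$, choose $T$ to contain a non-neighbor of the vertex in $A$. This is possible because $\Gamma$ contains no $K_{1,2k-1}$. A vertex of $T$ with a neighbor in $A$ has degree at most $|A|+o(k)$. Pair these vertices with distinct non-neighbors in $A\cup B$, taking the partners from $B$ if $|A|<k/2$, and remove the pairs. Add the other vertices of $T$ to $A$.

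Now $|A|+|B|$ is odd and both sets have at least two vertices. Each set is independent, or has at least $k/3$ vertices and induces maximum degree $o(k)$. Remove an independent triple from the set of odd size. What remains of each set splits into nonadjacent pairs, by Dirac's theorem in the complement.
\end{proof}

Suppose now that $2<\sigma<\infty$, and let $t=\lceil\sigma\rceil\ge3$. If $\sigma<t$, add to $S$ an isolated clique of $tk-|S|$ dummy vertices. A class contains at most one dummy, so it suffices to color the enlarged graph equitably. The clique has $(1-\Omega(1))k$ vertices, all low. In either case we may thus assume that
\[|S|=tk+p,\qquad |p|=o(k),\]
and that $\Gamma$ has no $\eta$-dense set, for some fixed $\eta\in(0,\eps]$.

A vertex of $S$ is \emph{available} for a class if it neither belongs to the class nor has a neighbor in it. We \emph{grow} a class from the empty set by repeatedly adding one available vertex, or two nonadjacent available vertices, and restoring safety. We never add more than $t+1$ vertices of $S$. The \emph{size} of a class will mean its number of vertices in $S$. All but $o(k)$ of the classes that we keep will be pairwise disjoint, so Observation~\ref{ob:count} applies throughout.

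\begin{lemma}\label{lem:grow}
The following statements hold.
\begin{enumerate}
\item[(a)] A grown class $I$ satisfies $|I|<200t$ and $\sum_{x\in I}|N_H(x)\cap S|\le\sum_{u\in I\cap S}D(u)$.
\item[(b)] Given a set $Y$ of high vertices, safety can be restored so that the new requests have at most $|Y|/2$ neighbors in $Y$. In particular, if $|Y|\ge2$ and all of $Y$ is available, then any vertex of $Y$ can be added so that at least $|Y|/4$ vertices of $Y$ stay available.
\end{enumerate}
\end{lemma}
\begin{proof}
Let $I$ have $a$ requests, and let $\beta=\sum_{u\in I\cap S}b(u)$. Then $ak/50\le\beta+3\eps ka$, so $a\le100\beta/k\le110(t+1)$. The requests send at most $3\eps ka\le2\beta/3$ edges to $S$. This proves~(a).

For~(b), add to $W$ all vertices of $C_i$ with more than $(400/k)\sum_{u\in Y}d_i(u)$ neighbors in $Y$. There are at most $k/400$ of them in each core. By Lemma~\ref{lem:gamma}(c), the new requests have at most $(400/k)\sum_{u\in Y}b(u)\le|Y|/2$ neighbors in $Y$. The last assertion follows because the high vertices are independent.
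\end{proof}

For every $Y\subseteq V(H)$ with $|Y|\le200t$, consider four sets: $A=S\setminus N_H[Y]$, its low vertices, its high vertices, and its vertices with more than $\eta k/5$ non-neighbors in $A$. Let $\mathcal A$ be the family of all these sets. Only $O(k^2)$ vertices lie in $S$ or have a neighbor there, so $|\mathcal A|=k^{O(1)}$.

Put $\xi=4^{-t}\eta/5$. A \emph{net} is a subset of $S$ that meets every member of $\mathcal A$ with at least $\xi k$ vertices. If $Q$ has $o(k)$ vertices, then $S\setminus Q$ is a net. With high probability, so is a random subset of $S\setminus Q$ with $\lceil\log^2k\rceil$ vertices.

\begin{lemma}\label{lem:net}
Let $Z_1,\dots,Z_{t-1}$ be nets. Starting from any one vertex of $S$, or from any two nonadjacent low vertices, we can grow a class by $t-1$ further vertices, one from each $Z_a$.
\end{lemma}
\begin{proof}
By Lemma~\ref{lem:grow}(a), at least $(t-2-i-o(1))k$ vertices are available after $i$ further low vertices have been added. If at some point $k/2$ high vertices are available, finish with high vertices from the remaining nets, using Lemma~\ref{lem:grow}(b). Otherwise, add low vertices from $Z_1,\dots,Z_{t-3}$. At least $(1-o(1))k$ vertices remain available. By Observation~\ref{ob:sparse}, some available $u\in Z_{t-2}$ has more than $\eta k/5$ available non-neighbors. One of these lies in $Z_{t-1}$, and we add it together with $u$.
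\end{proof}

We use the following structures as absorbers. A \emph{tree of classes} is a tree on vertices of $S$, together with one safe class of size $t+1$ for each of its edges. This class contains the two ends of the edge and $t-1$ private vertices of $S$. Any node $w$ can be \emph{released}: delete from each class the end that is closer to $w$. The classes then become disjoint, have size $t$, and cover all their former vertices except $w$.

\begin{lemma}\label{lem:tree}
For every set $Q$ of $o(k)$ vertices of $S$, there is a tree of $O(\log^2k)$ classes that avoids $Q$ and whose nodes include a net.
\end{lemma}
\begin{proof}
Call two nonadjacent vertices \emph{linked} if both are low, or if they have $\Omega(k)$ common high non-neighbors. By Lemma~\ref{lem:net} or Lemma~\ref{lem:grow}(b), a linked pair grows into a class of size $t+1$ whose other vertices avoid any given $o(k)$ vertices of $S$.

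Two low vertices have at least $(1-o(1))k$ common non-neighbors. At least $k/3$ of these are low, or at least $k/3$ are high. In either case, $k/3$ vertices are linked to both.

Passing to a subsequence, we may assume that the number of high vertices is either $o(k)$ or $\Omega(k)$. In the first case, add the high vertices to $Q$. In the second case, there are $\Omega(k^2)$ nonadjacent pairs of a high and a low vertex, since otherwise some edge would have degree sum $(t-o(1))k>\Theta$. Hence $\Omega(k)$ low vertices are each linked to $\Omega(k)$ high vertices. In this case any two high vertices are also linked.

Choose a net $Z\subseteq S\setminus Q$ with $\lceil\log^2k\rceil$ vertices, and a low root outside $Q\cup Z$. By the preceding paragraphs, we can join each vertex of $Z$ to the root by a path of at most four links, with new inner vertices outside $Q$. Now grow each link into a class, again using new vertices outside $Q$.
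\end{proof}

To cover most of $S$, we need random classes with exactly uniform marginals. For $v\in S$, let
\[F(v)=\{u\in N(v):|N(u)\cap N(v)|\ge(1-\eta/4)k\}.\]
Let $\mathcal Y$ consist of the members of $\mathcal A$ and all sets $N_H(x)\cap S$, $N(u)\cap N(v)$, and $F(v)$. Then $|\mathcal Y|=k^{O(1)}$. For an integer $j$, a set $U\subseteq S$ of $tj$ vertices is \emph{$\kappa$-typical} if $\bigl||U\cap Y|/j-|Y|/k\bigr|\le\kappa$ for all $Y\in\mathcal Y$.

\begin{lemma}\label{lem:uniform}
Let $\kappa=o(1)$ and $j\ge k^{0.9}$, and let $U$ be a $\kappa$-typical set of $tj$ vertices. There is a probability distribution on classes of size $t$ grown in $U$ under which every vertex of $U$ is used with probability $1/j$.
\end{lemma}
\begin{proof}
We first bound the cliques in $U$.

\begin{claim}\label{cl:clique}
Any $(1-\eta/8)j$ vertices of $U$ include a nonadjacent pair.
\end{claim}
\noindent\textit{Proof of Claim~\ref{cl:clique}.}~Suppose that they form a clique, and let $v$ be a low vertex in it. By typicality, all other vertices of the clique lie in $F(v)$, and hence $|F(v)|\ge(1-\eta/4)k$. As $d(v)\le(1+o(1))k$, any $\lceil(1-\eta/4)k\rceil$ vertices of $F(v)$ form an $\eta$-dense set, a contradiction.\hfill$\diamondsuit$\medskip

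By the separation theorem, it suffices to find, for each $w\colon U\to\mathbb R$, a class of size $t$ and weight at least $w(U)/j$. Rank $U$ by decreasing weight. By partial summation, it is enough to find a random class of size $t$ such that $f(x)\ge x$ for $x=1/j,2/j,\dots,t$, where $f(x)$ is its expected number of vertices of rank at most $xj$.

A \emph{greedy step} inspects the first $4^t$ available vertices of $U$. If one is low, we add it. Otherwise, we complete the class from these high vertices by Lemma~\ref{lem:grow}(b). By typicality and Lemma~\ref{lem:grow}(a), at most $(i+o(1))j$ vertices of $U$ are unavailable once $i$ low vertices have been added. Hence, for a suitable $\beta=o(1)$, the class $I_0$ grown by greedy steps satisfies
\begin{equation}\label{eq:rank}
\text{at least $i+1$ vertices have rank at most $(i+\beta)j$}\qquad(0\le i<t).
\end{equation}

For $1\le a<t$, grow $I_a$ in the same way, except that step $a$, if it is reached, inspects the first $\lfloor(1-\eta/9)j\rfloor$ available vertices. If $4^t$ of them are high, complete the class from those. Otherwise, add two nonadjacent low ones, by Claim~\ref{cl:clique}. Then $I_a$ satisfies~\eqref{eq:rank} for all $i\ne a-1$, and it has at least $a+1$ vertices of rank at most $(a-\eta/10)j$.

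Finally, the vertices of rank at most $(t-\xi/2)j$ form a net, by typicality. Lemma~\ref{lem:net} gives a class $I_*$ of size $t$ on these vertices that contains the vertex of rank one.

Choose each of $I_1,\dots,I_{t-1}$ with probability $\pi=\eta/(20t)$, choose $I_*$ with probability $4^t/j=o(1)$, and otherwise choose $I_0$. If $xj\le4^t$, then $I_*$ alone gives $f(x)\ge x$. Otherwise, write $x=i+y$ with $i$ an integer and $0<y\le1$.
\begin{itemize}
\item Suppose that $y\le1-\eta/10$, and that $y\ge\beta$ or $i=0$. Apart from $I_*$, every class contributes at least $i+1$, except that $I_{i+1}$ may contribute only $i$. Thus $f(x)\ge i+1-\pi-o(1)\ge x$.
\item If $y>1-\eta/10$ and $i\le t-2$, then $I_{i+1}$ contributes at least $i+2$. Thus $f(x)\ge i+1+\pi-o(1)\ge x$.
\item If $y<\beta$ and $i\ge1$, then the previous case gives $f(x)\ge f(i)\ge i+\pi-o(1)\ge x$.
\item If $y>1-\eta/10$ and $i=t-1$, then $f(x)\ge t-o(1)$, and $f(x)=t$ when $x\ge t-\xi/2$.\qedhere
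\end{itemize}
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:main} when $2<\sigma<\infty$]
By Lemma~\ref{lem:gamma}(c), any set of all but $o(k)$ vertices of $S$ contains two nonadjacent low vertices. Hence Lemma~\ref{lem:net} gives $|p|$ disjoint classes of size $t+1$. If $p<0$, shrink them to size $t-1$. Let $j_0=\lceil k^{0.9}\rceil$ and $q=tj_0$. By Lemma~\ref{lem:tree}, build $q(t-1)$ disjoint trees of classes on unused vertices, with $E=o(k)$ classes in total. The unused vertices of $S$ form a set $U$ of $t(k'+j_0)$ vertices, where $k'=k-|p|-E-q$. This set is $\kappa$-typical for some $\kappa=o(1)$.

While $|U|=tj>tj_0$ and $U$ is $(\kappa+k^{-0.1})$-typical, sample a class by Lemma~\ref{lem:uniform} and remove its vertices from $U$. Since the marginals are uniform, $|U\cap Y|/j$ is a martingale for each $Y\in\mathcal Y$. Its increments are at most $t/(j-1)$ in absolute value, and the squares of these bounds sum to $O(k^{-0.9})$. By Azuma's inequality and a union bound, the process reaches $j=j_0$ with positive probability.

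We now have $k'$ more classes, and $q$ vertices are left. Assign $t-1$ trees to each leftover vertex $v$. By Lemma~\ref{lem:net}, grow a class from $v$ using one node of each of these trees, and release those nodes. This gives $k$ disjoint safe classes that color $\Gamma$ equitably, so Proposition~\ref{prop:finish} applies.
\end{proof}

\section{Graphs with a Large Sparse Part}\label{s:large}
Suppose now that $s\to\infty$. We set
\[\gamma=\eps^3,\qquad\delta=\eps^{20},\qquad\alpha=\delta^4,\qquad\tau=4\log(1/\delta).\]
A low vertex $v$ is \emph{tight} if $d(v)\ge(1-\eps/2)k$. Our main task is to find an almost complete coloring with many vertices that can change color.

\begin{proposition}\label{prop:nibble}
There are disjoint classes $I_1,\dots,I_k\subseteq S$ and sets $M_c\subseteq I_c$ of low vertices with the following properties.
\begin{enumerate}
\item[(a)] We have $(1-4\delta)s\le|I_c|\le s$ and $|M_c|\ge s/7$. The light load of $I_c$ on each block is at most $k/75$.
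\item[(b)] Each tight vertex has two neighbors in $I_c\setminus M_c$ for at least $\gamma k$ colors $c$.
\item[(c)] For each high vertex $v$, at least $k/100$ colors $c$ satisfy $N(v)\cap I_c\subseteq M_c$ and $|N(v)\cap I_c|\le4$.
\item[(d)] For each color $e$, and for all but $\delta k$ colors $c$, at least $\gamma s/6$ vertices of $M_c$ have no neighbor in $I_e$.
\end{enumerate}
\end{proposition}

We begin with a single random class. Let $N'(v)$ consist of the vertices of $N(v)$ with more than $\eps k/5$ non-neighbors in $N(v)$. A \emph{test} is one of the functions $d_i/k$ on $S$, or the indicator of a set $N(v)$, $N'(v)$, or $N(v)\setminus N[u]$ with $uv\in E(\Gamma)$. Every test $f$ takes values in $[0,1]$ and satisfies $f(S)\le3k$, where $f(U)=\sum_{u\in U}f(u)$. Its support has at most $k^2$ vertices, and each vertex lies in $O(k^2)$ supports. For a constant $\rho\in[\alpha,1]$, call $U\subseteq S$ \emph{$\rho$-balanced} if $f(U)=\rho f(S)+o(k)$ uniformly over all tests.

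Let $U$ be $\rho$-balanced, and put $p=(1-3\delta)/(\rho k)$. We define a random independent set $J\subseteq U$, making all choices independently. Each high vertex of $U$ joins $J$ with probability $p$. Each low vertex $u\in U$ receives an exponential time $T_u$ of mean one. It joins $J$ if $T_u\le\tau_u$, no high neighbor is in $J$, and no low neighbor in $U$ has a smaller time. The threshold $\tau_u$ is chosen so that $\Pr[u\in J]=p$.

Such a threshold exists, and $p\le\tau_u\le\tau/(\rho k)$. Indeed, if $u$ has $h$ high and $\ell-1$ low neighbors in $U$, then
\[\Pr[u\in J]=(1-p)^h\,\frac{1-e^{-\ell\tau_u}}{\ell}\le\tau_u.\]
Here $h+\ell\le(1+o(1))\rho k$. With $x=\ell/(\rho k)$, the probability at $\tau_u=\tau/(\rho k)$ is at least
\[\frac{1-o(1)}{\rho k}\cdot\frac{e^{x-1}(1-e^{-\tau x})}{x}\ge\frac{(1-o(1))(1-\delta)}{\rho k}\ge p.\]
For $x\ge1/4$, the first inequality uses $e^{x-1}\ge x$. For $x\le1/4$, it uses $4/e>1$ and the fact that $(1-e^{-\tau x})/x$ is decreasing.

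Call a vertex \emph{awake} if it is high and in $J$, or low with time at most $\tau/(\rho k)$. Vertices are awake independently, each with probability at most $\tau/(\rho k)$. A vertex $u\in J$ is \emph{withdrawn} if, for some $i$ with $0<d_i(u)<\lambda k$, the other awake vertices $v$ with $d_i(v)\le d_i(u)$ satisfy $\sum_v d_i(v)>k/100$. Finally, a fair coin marks each vertex as \emph{fixed} or \emph{mobile}.

\begin{lemma}\label{lem:one}
The set $J$ has the following properties.
\begin{enumerate}
\item[(a)] Its non-withdrawn vertices have light load at most $k/75$ on every block. Each vertex is withdrawn with probability at most $\alpha/(\rho k)$.
\item[(b)] A tight vertex has two fixed neighbors in $J$ with probability at least $3\gamma$. A low vertex of $S$ has no neighbor in $J$ with probability at least $3\gamma$.
\item[(c)] With probability at least $1/30$, a given high vertex has at most four neighbors in $J$, all mobile.
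\item[(d)] Let $g$ be a function of the marked set $J$ that changes by at most $a_u$ when the membership or mark of $u$ changes. Then $\operatorname{Var}g=O_\eps(k^{-1}\sum_u a_u^2)$.
\end{enumerate}
\end{lemma}
\begin{proof}
(a) By considering a non-withdrawn vertex with the largest value $d_i(u)<\lambda k$, we see that the light load is at most $k/100+\lambda k\le k/75$. The sum in the definition of withdrawal is independent of the choices at $u$. By~\eqref{eq:basic}, its mean is at most $4\tau\eps k\le k/1000$. By the Chernoff bound, it exceeds $k/100$ with probability at most
\[2^{-k/(100d_i(u))}\le\frac{d_i(u)}{k}\,\lambda^{-1}2^{-1/(100\lambda)}\le\frac{d_i(u)}k\cdot\frac{\alpha}{2\tau}.\]
Now sum over $i$ and multiply by the probability that $u$ is awake.

(b) Call a vertex \emph{early} if it is high and in $J$, or low with time at most $p$. Let $v$ be tight. By Observation~\ref{ob:sparse} and balance, $N(v)\cap U$ contains at least $(1-o(1))(\eps\rho k)^2/50$ nonadjacent pairs. For such a pair $u,u'$, consider the event that both are early and fixed, while no other vertex of $N(v)\cup N(u)\cup N(u')$ is early. This event puts $u$ and $u'$ in $J$. The union has at most $(5+o(1))\rho k$ vertices in $U$, so the event has probability at least $(1-o(1))e^{-5}p^2/4$. These events are disjoint, and their total probability exceeds $3\gamma$.

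For every low $v$, we have $\Pr[N(v)\cap J\ne\emptyset]\le p|N(v)\cap U|-\Pr[|N(v)\cap J|\ge2]$. The right side is at most $1-3\gamma$ if $v$ is tight, and at most $1-\eps/2$ otherwise.

(c) The expected number of neighbors in $J$ is at most $2$. By Markov's inequality, the required probability is at least $\frac35\cdot\frac1{16}$.

(d) Resampling the choices at $w$ has an effect only if $w$ is awake before or afterwards, which has probability $O_\eps(1/k)$. It then affects only $w$ and its awake neighbors. By the Cauchy--Schwarz inequality, the expected squared change is
\[O_\eps\Bigl(k^{-1}a_w^2+k^{-2}\sum_{u\in N(w)}a_u^2\Bigr).\]
Sum over $w$ and apply the Efron--Stein inequality.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{prop:nibble}]
We work in rounds, starting from $U=S$ and $\rho=1$. In a round, we sample $r=\lfloor\alpha\rho k\rfloor$ independent copies $J_c$ of $J$, indexed by new colors. Let $I_c$ consist of the vertices of $J_c$ that are not withdrawn and lie in no other copy. Let $M'_c$ be the set of low mobile vertices of $J_c$, and let $M_c=M'_c\cap I_c$. Let $F_c$ be the set of low vertices of $U$ with no neighbor in $J_c$. We then pass to
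\[U'=U\setminus\bigcup_cJ_c,\qquad\rho'=\rho e^{-\alpha(1-3\delta)}.\]
We stop when $\rho<\alpha$, which takes $O_\eps(1)$ rounds. Every $u\in U$ satisfies
\begin{equation}\label{eq:loss}
\Pr[u\in U']=(1-p)^r=\rho'/\rho+o(1),\qquad\Pr[u\in J_c\setminus I_c]\le2\alpha/(\rho k).
\end{equation}

We fix the outcomes of the rounds one at a time. The \emph{tracked sets} of a round are $S$, the set of low vertices, and the sets $F_e$ from earlier rounds. Split the intersection of each tracked set with $U$ into at most $s+1$ pieces of at most $k$ vertices. During this round, we treat the indicators of these pieces as additional tests. The bad events are as follows:
\begin{itemize}
\item for a test $f$, the value $f(U')$ differs from its mean by more than $k^{2/3}$;
\item a tight vertex has two fixed neighbors in $I_c$ for fewer than $2\gamma r$ new colors;
\item a high vertex satisfies the event of Lemma~\ref{lem:one}(c) for fewer than $r/50$ new colors.
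\end{itemize}
We call a quantity \emph{negligible} if it is $o(k^{-a})$ for every fixed $a$.

\begin{claim}\label{cl:local}
With positive probability no bad event occurs. Conditioning on this changes by a negligible amount the probability of any event determined by the choices at $k^{O(1)}$ vertices.
\end{claim}
\noindent\textit{Proof of Claim~\ref{cl:local}.}~By the Chernoff bound, an event of the third kind has negligible probability. So does the event $f(J_c)>\log^2k$, for any test $f$. For an event of the first kind, use its test $f$. For one of the second kind, at a vertex $v$, let $f$ indicate $N(v)$; the count in question has mean at least $(3\gamma-3\alpha)r$, by Lemma~\ref{lem:one}(b) and~\eqref{eq:loss}.

Replace each $J_c$ with $f(J_c)>\log^2k$ by the empty set. This has a negligible effect on probabilities and means. Afterwards, changing one copy changes the relevant quantity by $O(\log^2k)$. By McDiarmid's inequality, the bad event has negligible probability.

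Each bad event depends on the choices at $k^{O(1)}$ vertices, and the choices at each vertex affect $k^{O(1)}$ bad events. Apply Theorem~\ref{thm:lll}(a), using its last statement for both an event and its complement.\hfill$\diamondsuit$\medskip

Condition on the absence of bad events. Then $U'$ is $\rho'$-balanced, and each tracked set $Y$ satisfies
\begin{equation}\label{eq:track}
|Y\cap U'|=(\rho'/\rho)|Y\cap U|+o(|S|).
\end{equation}
By induction, $U$ has $(\rho+o(1))|S|$ vertices in every round, and at least $(0.4\rho-o(1))|S|$ of them are low. Call a color $c$ of the round \emph{good} if
\begin{gather*}
\bigl||J_c|-(1-3\delta)s\bigr|\le\delta s/2,\qquad|M'_c|\ge s/6,\qquad|F_c|\ge\gamma\rho|S|,\\
\sum_{u\in S}|N(u)\cap J_c|^2\le ks^{3/2},\qquad|J_c\setminus I_c|\le\delta^2s.
\end{gather*}
Call two colors $c,e$ \emph{compatible} if at least $\gamma s/5$ vertices of $M'_c$ have no neighbor in $J_e$, and the same holds with $c$ and $e$ exchanged.

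\begin{claim}\label{cl:global}
The outcome of the round can be chosen so that all but $10\delta^2r$ new colors are good, and all but $o(k^2)$ pairs of a new color and an earlier good color are compatible.
\end{claim}
\noindent\textit{Proof of Claim~\ref{cl:global}.}~Each variable to which we apply Chebyshev's inequality is a sum of at most $|S|=sk$ indicators, each depending on the choices at $O(k)$ vertices. By Claim~\ref{cl:local}, conditioning changes its second moment about the unconditioned mean by $o(s^2)$. Similarly, the expectations to which we apply Markov's inequality change by $o(s)$. We may therefore compute without conditioning.

The variables $|J_c|$ and $|M'_c|$ have means $(1-3\delta+o(1))s$ and at least $0.19s$. Their variances are $O_\eps(s)$, by Lemma~\ref{lem:one}(d). The variable $|F_c|$ has mean at least $1.1\gamma\rho|S|$ and variance $O_\eps(k|S|)=o(|S|^2)$. The sum in the fourth condition has mean $O_\eps(sk)$, as we see by counting awake neighbors. Thus each of the first four conditions fails with probability $o(1)$. By~\eqref{eq:loss}, the fifth fails with probability at most $3\delta^2$.

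Now let $e$ be an earlier good color. Its round removed at most an $\alpha+o(1)$ fraction of the vertices then present. Together with~\eqref{eq:track}, this gives $|F_e\cap U|\ge\gamma\rho|S|/2$ in the present round. So $|M'_c\cap F_e|$ has mean at least $(1-3\delta)\gamma s/4$ and variance $O_\eps(s)$. The number of vertices of $M'_e$ with no neighbor in $J_c$ has mean at least $\gamma s/2$. Its variance is $O_\eps(s^{3/2})$, by Lemma~\ref{lem:one}(d) with $a_u=|N(u)\cap M'_e|$. Hence $c$ and $e$ are compatible with probability $1-o(1)$. Apply Markov's inequality to the two numbers of failures.\hfill$\diamondsuit$\medskip

Summing a geometric series, we find that the total number of colors is $(1+O(\alpha))k/(1-3\delta)$. This lies between $(1+2\delta)k$ and $(1+4\delta)k$. Discard the $O(\delta^2k)$ colors that are not good. Then discard the colors that are incompatible with more than $\delta k/2$ good colors. There are $o(k)$ of these, since a round has at most $\alpha k$ colors. Keep exactly $k$ of the remaining colors.

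At most $4\delta k$ colors have been discarded in total, so (b) and (c) follow from the absence of bad events. Property~(a) follows from goodness and Lemma~\ref{lem:one}(a). Property~(d) follows from compatibility, since $|M'_c\setminus M_c|\le\delta^2s$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:main} when $\sigma=\infty$]
Start with the classes of Proposition~\ref{prop:nibble}, which are safe. We restore safety after every insertion. A vertex will leave a class only if this is its original class $I_c$ and the vertex lies in $M_c$, and it will do so at most once. Thus Observation~\ref{ob:count} applies, and property~(b) remains true.

We first color the uncolored high vertices, of which there are at most $4\delta sk$. They are pairwise nonadjacent, and each is adjacent to at most $8\eps k$ requests. Hence, at its turn, such a vertex $v$ has at least $k/200$ colors as in~(c) that are on no request adjacent to $v$. Give $v$ the one among these colors that has been used least often in this stage, and uncolor its at most four neighbors in that class. Each class gains and loses $O(\delta s)$ vertices of $S$. Next, uncolor $O(\delta s)$ further vertices of each $M_c$, so that every class has at most $\lfloor s\rfloor$ vertices of $S$. Now $O(\delta sk)$ vertices of $S$ are uncolored, and all are low.

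Every uncolored low vertex $v$ will always have at least $\gamma k/2$ colors that appear on none of its neighbors. Indeed, by~\eqref{eq:R}, it has at most $d(v)+b(v)/2+k^{2/3}$ neighbors in $S\cup R$. If $v$ is tight, this is at most $(1+o(1))k$, and $\gamma k$ colors appear twice among these neighbors. If $v$ is not tight, then
\[d(v)+b(v)/2=\tfrac34D(v)+\tfrac14d(v)\le(1-\eps/8+o(1))k.\]

Give each color a target of $\lfloor s\rfloor$ or $\lceil s\rceil$ vertices of $S$, with the targets summing to $|S|$. While some $v\in S$ is uncolored, choose a color $e$ that is below its target. We will find a color $c\ne e$ that is absent from the neighborhood of $v$, and a vertex $w\in M_c$ that has never left its class and has no neighbor of color $e$. We then move $w$ to class $e$ and put $v$ into class $c$. This brings $e$ closer to its target and leaves the other counts unchanged. We allow each color to play the role of $c$ at most $\sqrt\delta s$ times.

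It remains to find $c$ and $w$. There are $O(\delta sk)$ steps, so only $O(\sqrt\delta k)$ colors reach their limit. Class $e$ has received $O(\sqrt\delta s)$ new vertices of $S$. Suppose that it has $a$ requests. When a request was made, at least $k/50-k/75=k/150$ of the light load on its block came from new vertices of $S$ and earlier requests. Therefore
\[ak/150\le O(\sqrt\delta sk)+3\eps ka,\]
which gives $a=O(\sqrt\delta s)$. All additions to class $e$ thus have $O(\sqrt\delta sk)$ neighbors in $S$ in total. The sets $M_c$ are disjoint, so only $O(\sqrt\delta k/\gamma)$ of them contain more than $\gamma s/12$ of these neighbors.

Exclude these colors, the colors at their limit, the exceptions in~(d), and $e$ itself. This excludes $O(\eps^7k)<\gamma k/2$ colors, so some remaining color $c$ is absent from the neighborhood of $v$. By~(d), at least $\gamma s/12$ vertices of $M_c$ have no neighbor of color $e$. Only $O(\sqrt\delta s)$ vertices of $M_c$ have left their class, so $w$ exists.

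The process ends with safe classes that color $\Gamma$ equitably. Proposition~\ref{prop:finish} completes the proof.
\end{proof}

\section{Conclusion}
Theorem~\ref{thm:main} establishes Conjecture~\ref{conj} for all but finitely many $k$. Our argument does not cover $4\le k<k_0$, and we have not extracted explicit values of $k_0$ or $\zeta$.

By Lemma~\ref{lem:tutte}, the theorem is also a local criterion: if $k\ge k_0$, $\theta(G)\le(2+\zeta)k$, and every subgraph on at most $2k$ vertices is equitably $k$-colorable, then so is $G$. We do not know the largest $\zeta$ for which this holds. We also leave open whether the theorem has a version for list colorings. The main difficulty lies in Proposition~\ref{prop:finish}, where the choice of palettes relies on all vertices having the same $k$ colors.

\end{document}
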